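\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newenvironment{preuve}[1][]
{\vskip 2mm \noindent{\bf Proof#1. }}{\hfill$\Box$ \vskip 2mm}

\newcommand{\bfe}{\mathbf{E}}
\newcommand{\bfp}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\jap}[1]{\langle #1\rangle_Q}

\begin{document}

\title{\bf Percolation of thickened vortex lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
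\maketitle

\begin{abstract}
  We prove that the percolation threshold of a three-dimensional speckle
  pattern is zero. More precisely, let $\psi$ be a complex field on $\R^3$
  whose real and imaginary parts are independent Bargmann-Fock fields, or
  independent band-limited Gaussian fields. Then for every $\delta>0$, the
  dark region $\{|\psi|<\delta\}$ around the vortex lines of $\psi$ almost
  surely has an unbounded component, and for $\delta\le1$ such components
  fill a fraction at least $c\delta^C$ of space. For the band-limited model,
  simulations had suggested a small positive threshold. For a wide class of
  Gaussian maps from $\R^d$ to $\R^k$, we show that the threshold vanishes
  exactly when $d\geq k+1$. The main intermediate result is that the sublevel
  sets of any Lipschitz function of such a map have a sharp phase transition,
  with no assumption of monotonicity.
\end{abstract}

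\tableofcontents

\section{Introduction}

This paper shows that, in a three-dimensional random wave, one can travel to
infinity while keeping the intensity below any prescribed positive level. The
question belongs to two subjects. One is the statistical geometry of vortex
lines and speckle patterns, where it has been approached by simulation. The
other is the percolation theory of smooth Gaussian fields, whose tools were
mostly built for planar models or for increasing events. The dark region of a
complex wave in space is not planar, and is not a monotone function of the
wave.

We begin with a short review of both subjects. We then state the results,
describe the method, explain the relation with the conjecture on infinite
vortex lines, and list a few questions.

\paragraph{Vortex lines and speckle patterns.}

The zero set of a generic smooth function $\psi:\R^3\to\C$ is a union of
curves, its \emph{vortex lines}. When $\psi$ is a stationary Gaussian field,
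local quantities such as their mean length can be computed
exactly~\cite{BerryDennis}. Their global behaviour has been studied
numerically and by field theory, in cosmology~\cite{VV}, in
optics~\cite{ODFP} and in statistical physics~\cite{NahumChalker}.

The intensity $|\psi|^2$ is called a \emph{speckle pattern}. It is the
standard random potential in experiments on the localization of cold atoms.
A classical particle of energy $\delta^2$ in this potential is confined to a
component of $\{|\psi|<\delta\}$. To attribute the absence of transport to
quantum interference, one therefore needs to know the \emph{percolation
  threshold}, below which all these components are bounded. Pilati, Giorgini,
Modugno and Prokof'ev~\cite{PGMP} studied the isotropic model obtained by
removing the high frequencies from a complex white noise. From simulations on
a grid, they estimated the critical volume fraction to be about $0.4$ in the
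plane and $4(1)\cdot10^{-4}$ in space. For the speckle used in the
experiment~\cite{Jen}, the threshold was bounded numerically by
$4(1)\cdot 10^{-3}$ times the mean intensity. To our knowledge, it had not
been decided whether the threshold in space is positive or zero.

\paragraph{Percolation.}

Beffara and Gayet~\cite{BG} proved box-crossing estimates for the nodal lines
of the real Bargmann-Fock field in the plane. Their main obstacle was that an
analytic field is determined by its restriction to any open set. They overcame
it by passing to an approximate model, accurate enough to detect crossings but
forgetful enough to be nearly independent at a distance. To this model they
applied an abstract percolation theorem with controlled constants.

It was later shown that the critical level of a real planar field is
zero~\cite{RV,MRV}. This is the planar counterpart of our result, and it rests
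on planar duality. In dimension at least three, the nodal hypersurface of the
real Bargmann-Fock field has an unbounded component~\cite{DRRV}. These results
concern a single real equation.

A phase transition is called \emph{sharp} if connection probabilities decay
quickly in the whole subcritical phase. Duminil-Copin, Raoufi and
Tassion~\cite{DRT,DRT2} showed how to prove sharpness with the OSSS
inequality~\cite{OSSS}. For the excursion sets of a real Gaussian field,
sharpness was obtained by Severo~\cite{Severo} for positive short-range
kernels, by Dewan and Muirhead~\cite{DM} for kernels with compact support,
and by Muirhead~\cite{Muirhead} for sums of independent finite-range fields.
The last two classes contain no analytic field.

\paragraph{The main result.}

Let $\psi=f_1+if_2$, where $f_1$ and $f_2$ are independent centered
stationary Gaussian fields on $\R^d$, with the same covariance $K$. We have
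two cases in mind:
\begin{equation}\label{models}
  K(x)=e^{-|x|^2/2}\qquad\text{and}\qquad
  K(x)=\int_{|\xi|\le1}e^{ix\cdot\xi}\,d\xi .
\end{equation}
The first is the Bargmann-Fock field, and the second is the band-limited
speckle of~\cite{PGMP}. Both are analytic. In the second case $K$ changes
sign and is not integrable. We call $\{|\psi|<\delta\}$ the \emph{dark
  region}, and we denote by $\Theta(\delta)$ the probability that the origin
lies in one of its unbounded components. By the ergodic theorem,
$\Theta(\delta)$ is the fraction of space that these components occupy.

\begin{theorem}\label{main}
  Let $d=3$ and let $\psi$ be one of the two fields~\eqref{models}. Almost
  surely, for every $\delta>0$, the set $\{|\psi|<\delta\}$ has an unbounded
  connected component. Moreover, there are $c,C>0$ such that
  $$\forall\delta\in(0,1],\quad \Theta(\delta)\geq c\,\delta^{C}.$$
\end{theorem}

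\begin{remark}
  We prove the more general Theorem~\ref{general}, for Gaussian maps
  $\R^d\to\R^k$ with $d\ge k+1$. It requires neither isotropy nor positive
  correlations. It covers, for instance, any three-dimensional speckle whose
  spectral measure is uniform on a smooth bounded domain, such as an
  arbitrarily thin spherical shell. It does not cover exactly monochromatic
  waves in $\R^3$, whose spectral measure is singular.
\end{remark}

The condition on the dimension is optimal, again by Theorem~\ref{general}. In
particular:

\begin{theorem}\label{plane}
  Let $d=2$ and let $\psi$ be one of the two fields~\eqref{models}. There is
  $\delta>0$ such that almost surely all the components of
  $\{|\psi|<\delta\}$ are bounded.
\end{theorem}

\paragraph{Some heuristics.}

The proof has two steps: a symmetry provides crossings at
every scale, and an abstract theorem is applied to an approximation of the
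field which, as in~\cite{BG}, is no longer rigid.

The crossings come from a topological obstruction. By the Borsuk-Ulam
theorem, the zero set of an odd map $\R^3\to\C$ crosses every spherical shell
centered at the origin. The field $(\psi(x)-\psi(-x))/\sqrt2$ is odd, and on
a large ball far from the origin it is uniformly close to a copy of $\psi$.
Hence the dark region contains long paths at every scale, with probability
bounded from below. Forcing a defect by a twisted boundary condition in this
way is a classical device in statistical physics.

These paths cannot be glued together, since two curves in space have no
reason to meet. We argue instead that long paths at every scale are
incompatible with subcriticality. This calls for a sharpness theorem for
events which are not monotone in the field.

\paragraph{Sharpness.}

Let $F:\R^d\to\R^k$ be a random field and let $\varphi:\R^k\to\R$. Write
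$\Lambda_n=[-n,n]^d$. For $n\geq2$, let $\theta_n(\ell)$ be the probability
that $\{\varphi(F)<\ell\}$ contains a path from $\Lambda_1$ to
$\partial\Lambda_n$. Set $\theta_0=\theta_1=1$ and
$\theta_\infty=\lim_n\theta_n$.

\begin{theorem}\label{sharp}
  Let $F$ be a Gaussian field satisfying the decay condition~\eqref{decay}
  below. There are $c,C>0$ such that for every $1$-Lipschitz function
  $\varphi:\R^k\to\R$, every $\ell\in\R$ and every $\Delta\in(0,1]$, at least
  one of the following holds:
  \begin{enumerate}
  \item $\theta_\infty(\ell)\geq c\,\Delta^C$;
  \item $\theta_n(\ell-\Delta)\leq\exp(-n^{c})$ for all large enough $n$.
  \end{enumerate}
\end{theorem}

To prove it, we write $F$ as a sum of independent contributions of cubes, and
we erase each contribution wherever it is very small. The resulting field is
within $\ep$ of $F$ everywhere, each of its terms has a bounded random
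support, and it is still a Lipschitz function of the Gaussian noise. It plays
the part of the lattice model in~\cite{BG}, and it can be explored locally.

We borrow the exploration from~\cite{DRT}, and the idea of bounding
influences by Gaussian isoperimetry from~\cite{DM}. The observation that a
fractional power of the revealment is enough comes from~\cite{Muirhead}. The
new point is the treatment of the terms with an unusually large support. They
must be inspected from far away, but they are rare, and isoperimetry shows
that their influence is small enough to pay for this.

\paragraph{The vortex line conjecture.}

It is expected that $\psi$ has infinite vortex lines in
$\R^3$~\cite{VV,NahumChalker}. In the simulations of~\cite{ODFP}, about three
quarters of the lines percolate. The closest rigorous work that we know of is
that of Sheffield and Yadin~\cite{SY} on a lattice analogue, tricolor
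percolation. They prove that for some parameters there are macroscopic lines
at every scale, and they leave the existence of infinite lines open.

An infinite vortex line lies in every dark region, so Theorem~\ref{main}
confirms a prediction of the conjecture. It does not prove the conjecture:
our unbounded components could consist of finite loops which nearly touch.

\paragraph{Questions.}

\begin{itemize}
\item {\bf What is the right exponent?} Clearly
  $\Theta(\delta)\le\bfp[|\psi(0)|<\delta]=O(\delta^2)$. A positive density
  of infinite vortex lines would make $\delta^2$ the true order. Our exponent
  $C$ is much larger.
\item {\bf Does Theorem~\ref{main} hold for monochromatic waves in $\R^3$?}
  Our argument applies to complex monochromatic waves in $\R^n$ for $n\geq4$,
  see Remark~\ref{mono}. For $n=3$ there is no white noise representation of
  the kind that we use.
\item {\bf Is the unbounded dark component unique?} Our proof gives no
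  information on this point.
\end{itemize}

\paragraph{Structure of the article.}

Section~\ref{ineq} presents the two abstract inequalities on which the proof
relies. Section~\ref{gauss} introduces our class of Gaussian fields and checks
that it contains the examples. In Section~\ref{dark} we construct the twisted
fields, and we prove Theorems~\ref{main} and~\ref{plane} assuming
Theorem~\ref{sharp}. The latter is proved in Section~\ref{proofsharp}. The
appendix contains the topological lemma.

Throughout, $B(x,r)$ is a closed Euclidean ball. Unless stated otherwise, the
positive constants $c$ and $C$ depend only on the law of the field and may
change from line to line.

\section{Two inequalities}\label{ineq}

\subsection{The OSSS inequality}

Let $\omega=(\omega_i)_{i\in I}$ be a finite family of independent random
variables with values in arbitrary measurable spaces, and let $A$ be an event
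depending on $\omega$. The \emph{influence} of $\omega_i$ is
$$\Inf_i(A)=\bfp\big[\un_A(\omega)\neq\un_A(\omega^i)\big],$$
where $\omega^i$ is obtained by resampling $\omega_i$ independently. An
\emph{algorithm} reveals the variables one at a time, choosing each index as a
function of the values already seen.

\begin{theorem}[\cite{OSSS}, see also \cite{DRT2}]\label{osss}
  Suppose that an algorithm determines whether $A$ occurs, and let $r_i$ be
  the probability that it reveals $\omega_i$. Then
  $$\bfp[A]\,(1-\bfp[A])\leq\sum_{i\in I}r_i\,\Inf_i(A).$$
\end{theorem}

\begin{remark}\label{group}
  If $\omega_i$ is itself a countable family of independent variables, its
  influence is at most the sum of their influences. For a finite family this
  follows by resampling them one after the other. The countable case follows
  by approximating $\un_A$ in $L^1$ by functions of finitely many variables.
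\end{remark}

\subsection{Gaussian isoperimetry and rare events}

Let $\xi=(\xi_n)_{n\geq1}$ be independent standard normal variables. We say
that a measurable function $u(\xi)$ is \emph{Lipschitz} if
$|u(\xi+h)-u(\xi)|\leq C_u\|h\|$ for some constant $C_u$ and all
$h\in\ell^2$. Such a function is almost surely G\^ateaux differentiable along
$\ell^2$, see~\cite[Section 5.11]{Bogachev}. We denote its gradient by $Du$.

The next lemma is a form of the $L^1$ logarithmic Sobolev inequality,
see~\cite{Ledoux}.

\begin{lemma}\label{iso}
  There is a universal constant $C$ with the following property. Let $u(\xi)$
  be bounded and Lipschitz, with median $m$. Let $E$ be an event, possibly
  depending on additional randomness, with $\bfp[E]\leq p\leq1$. Then
  $$\bfe\big[|u-m|\,\un_E\big]\leq\frac{C}{\sqrt{\log(e/p)}}\;\bfe\|Du\|.$$
\end{lemma}

\begin{preuve}
  Let $\mathcal I$ be the Gaussian isoperimetric profile. It satisfies
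  $\mathcal I(r)=\mathcal I(1-r)$, and
  $\mathcal I(r)\geq c\,r\sqrt{\log(e/r)}$ for $r\leq1/2$. In finite
  dimension, the isoperimetric inequality and the coarea formula give
  \begin{equation}\label{coarea}
    \int_\R\mathcal I\big(\bfp[u>t]\big)\,dt\leq\bfe\|Du\|.
  \end{equation}
  The general case of~\eqref{coarea} follows by applying it to
  $\bfe[u\,|\,\xi_1,\dots,\xi_N]$ and using Jensen's inequality and Fatou's
  lemma.

  The function $r\sqrt{\log(e/r)}$ is increasing on $(0,1]$. Considering
  separately $r\le p$ and $r>p$, we get
  $\min(p,r)\leq C\,\mathcal I(r)/\sqrt{\log(e/p)}$ for all $r\leq1/2$. Now
  $$\bfe\big[|u-m|\un_E\big]\leq\int_0^\infty
  \Big(\min\big(p,\bfp[u>m+t]\big)+\min\big(p,\bfp[u<m-t]\big)\Big)dt .$$
  Both probabilities on the right are at most $1/2$, so~\eqref{coarea}
  concludes the proof.
\end{preuve}

\section{Gaussian fields}\label{gauss}

\subsection{Various conditions}

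Let $d\geq2$ and $k\geq1$. We consider centered stationary Gaussian fields
$F:\R^d\to\R^k$ of the form
\begin{equation}\label{rep}
  F(x)=\sum_{j\geq0}\int_{\R^d}q_j(x-y)\,W_j(dy).
\end{equation}
The $W_j$ are independent $\R^k$-valued white noises, and the kernels $q_j$
are $C^2$ functions with values in the $k\times k$ real matrices. One should
think of the $j$-th term as having correlation length $2^j$. The first
condition below is always in force, and the other two are used only in
Section~\ref{dark}.

\begin{itemize}
\item \emph{(Decay)} There are $a\in(0,1]$, $\beta>d$ and $C>0$ such that for
  all $j\geq0$, all $x\in\R^d$ and all multi-indices $\alpha$ with
  $|\alpha|\leq2$,
  \begin{equation}\label{decay}
    \int_{B(x,2^j)}|\partial^\alpha q_j(y)|^2\,dy\leq
    C\,4^{-aj}\big(1+2^{-j}|x|\big)^{-2\beta}.
  \end{equation}
\item \emph{(Symmetry)} One of the following holds.
  \begin{itemize}
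  \item[(S1)] Every $q_j$ is an even function.
  \item[(S2)] We have $d=3$ and $k=2$, and after identifying $\R^2$ with
    $\C$, every matrix $q_j(x)$ is the multiplication by a complex number.
  \end{itemize}
\item \emph{(Non-degeneracy)} The covariance matrix of $F(0)$ is invertible.
\end{itemize}

Condition (S2) describes a speckle whose spectrum need not have a center of
symmetry.

\subsection{Examples}

A single kernel whose derivatives of order at most $2$ are
$O(|x|^{-\beta})$, for some $\beta>d$, satisfies~\eqref{decay}. This covers
$k$ independent Bargmann-Fock fields, for which $q_0$ is a multiple of
$e^{-|x|^2}\mathrm{Id}$ and $q_j=0$ for $j\geq1$. The sum over $j$ is there to
allow singular spectral densities.

\begin{lemma}\label{examples}
  Let $g,h:\R^d\to\R$ be smooth. Assume that $\{h\geq0\}$ is compact and that
  $\nabla h$ does not vanish on $\{h=0\}$. Let $s>-1$ and
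  $\rho=g^2h^s\un_{\{h>0\}}$.
  \begin{enumerate}
  \item If $g$ and $h$ are even, a field with $k$ independent real components
    of spectral density $\rho$ has a representation~\eqref{rep}
    satisfying~\eqref{decay} and (S1).
  \item If $d=3$, the circularly symmetric complex field with spectral
    density $\rho$ has a representation~\eqref{rep} satisfying~\eqref{decay}
    and (S2).
  \end{enumerate}
\end{lemma}

\begin{preuve}
  Choose smooth functions $\chi_j$ with $\sum_{j\ge0}\chi_j^2=1$ on
  $(0,\infty)$ and $|\chi_j^{(m)}|\leq C_m2^{jm}$ for all $m$. We require
  $\chi_0$ to be supported in $[1/2,\infty)$, and $\chi_j$ in
  $[2^{-j-1},2^{1-j}]$ for $j\geq1$. Define scalar kernels by their Fourier
  transforms $\hat q_j=g\,h^{s/2}\chi_j(h)$. Then
  $\sum_j|\hat q_j|^2=\rho$, so that~\eqref{rep} has the required law up to a
  constant factor. In the first case the $q_j$ are real and even.

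  The support of $\hat q_j$ has measure $O(2^{-j})$, and the derivatives of
  order $m$ of $\xi^\alpha\hat q_j(\xi)$ are $O(2^{jm-js/2})$. By
  Plancherel's theorem, for every integer $m$ and $|\alpha|\le2$,
  $$\int_{\R^d}\big(1+2^{-j}|y|\big)^{2m}|\partial^\alpha q_j(y)|^2dy
  \leq C_m2^{-j(1+s)}.$$
  This implies~\eqref{decay} with $\beta=d+1$ and $a=\min(1,(1+s)/2)$.
\end{preuve}

The band-limited field of~\eqref{models} corresponds to $g=1$,
$h=1-|\xi|^2$ and $s=0$.

\begin{remark}\label{mono}
  The monochromatic wave on $\R^n$ has the uniform measure on $\Ss^{n-1}$ as
  its spectral measure. Its restriction to $\R^d$, for $d<n$, has spectral
  density proportional to $(1-|\xi|^2)^{(n-d-2)/2}$ on the unit ball, so
  Lemma~\ref{examples} applies to it. Taking $d=k+1$, Theorem~\ref{general}
  below shows that the dark region of $k$ independent monochromatic waves on
  $\R^n$ percolates at every level $\delta>0$, as soon as $n\geq k+2$.
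\end{remark}

\subsection{Elementary estimates}

The following bound combines Dudley's inequality with the Borell-TIS
inequality, see~\cite[Theorems 1.3.3 and 2.1.1]{AdlerTaylor}.

\begin{lemma}\label{sup}
  Let $X$ be a centered Gaussian process with values in $\R^m$, on a ball of
  radius $r\geq1$ in $\R^d$. Suppose that $\bfe|X(x)|^2\leq\si^2$ and
  $\bfe|X(x)-X(y)|^2\leq\lambda^2|x-y|^2$ for all $x,y$, where
  $0<\si\leq\lambda$. Then $X$ has a continuous version, and
  $$\forall t\geq0,\quad
  \bfp\Big[\sup|X|>\si\big(C\sqrt{\log(2r\lambda/\si)}+t\big)\Big]
  \leq Ce^{-ct^2},$$
  where $c$ and $C$ depend only on $d$ and $m$.
\end{lemma}

\begin{lemma}\label{basic}
  Assume~\eqref{decay}. Then $F$ is almost surely $C^1$, and the supremum of
  $|\nabla F|$ over any bounded set has Gaussian tails. The covariance of $F$
  tends to zero at infinity, and $F$ is ergodic. Moreover, with $\kappa=a/2$,
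  \begin{equation}\label{tail}
    \forall R\geq1,\quad
    \sum_{j\geq0}\int_{\R^d}|q_j(y)|^2\min\big(1,|y|/R\big)^2dy
    \leq CR^{-2\kappa}.
  \end{equation}
\end{lemma}

\begin{preuve}
  Cover $\R^d$ by balls of radius $2^j$ with bounded overlap. Since
  $2\beta-2\kappa>d$, summing~\eqref{decay} gives
  $$\int_{\R^d}\big(1+2^{-j}|y|\big)^{2\kappa}|\partial^\alpha q_j(y)|^2dy
  \leq C4^{-aj}\qquad(|\alpha|\leq2).$$
  In particular $\sum_j\|\partial^\alpha q_j\|_{L^2}^2<\infty$. The first two
  claims follow from Lemma~\ref{sup} applied to $F$ and $\nabla F$. The
  covariance is a uniformly convergent sum of convolutions of $L^2$
  functions, so it tends to zero. For a stationary Gaussian field this
  implies ergodicity. Finally, $\kappa<a$ gives
  $\sum_j\int|y|^{2\kappa}|q_j(y)|^2dy<\infty$, and
  $\min(1,|y|/R)^2\leq(|y|/R)^{2\kappa}$.
\end{preuve}

\section{Percolation of the dark region}\label{dark}

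In this section $\varphi(v)=|v|$. Thus $\theta_n(\delta)$ refers to the set
$\{|F|<\delta\}$, and $\Theta(\delta)$ is the probability that the origin lies
in an unbounded component of this set. Here is the general form of our result.

\begin{theorem}\label{general}
  Let $F:\R^d\to\R^k$ be a field of the form~\eqref{rep}
  satisfying~\eqref{decay}.
  \begin{enumerate}
  \item Assume that $d\geq k+1$ and that (S1) or (S2) holds. Then almost
    surely, for every $\delta>0$, the set $\{|F|<\delta\}$ has an unbounded
    component. Moreover $\Theta(\delta)\geq c\,\delta^C$ for all
    $\delta\in(0,1]$.
  \item Assume that $d\leq k$ and that $F$ is non-degenerate. Then there is
    $\delta>0$ such that almost surely all the components of $\{|F|<\delta\}$
    are bounded.
  \end{enumerate}
\end{theorem}

\begin{preuve}[ of Theorems~\ref{main} and~\ref{plane}]
  By Section~\ref{gauss}, the two fields~\eqref{models} are non-degenerate
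  and satisfy~\eqref{decay} and (S1), with $k=2$. Apply
  Theorem~\ref{general} with $d=3$ and with $d=2$.
\end{preuve}

The first assertion of Theorem~\ref{general} will follow from
Theorem~\ref{sharp} and the next proposition.

\begin{proposition}\label{cross}
  Under the hypotheses of the first assertion of Theorem~\ref{general}, there
  is $c>0$ with the following property. For every $\delta>0$ and all $R$
  large enough, depending on $\delta$, with probability at least $c$ the set
  $\{|F|<\delta\}$ contains a path from $B(0,R)$ to $\partial B(0,2R)$.
\end{proposition}

\subsection{Proof of Theorem~\ref{general}}

\begin{preuve}[ of the first assertion]
  Let $\delta\in(0,1]$. Apply Proposition~\ref{cross} at level $\delta/4$ with
  $R=(n+2)\sqrt d$. The path that it provides starts in one of $O(n^d)$ cubes
  $z+\Lambda_1$, with $z\in\Z^d$, and leaves $z+\Lambda_n$. By stationarity,
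  $\theta_n(\delta/4)\geq cn^{-d}$ for all large $n$. This rules out the
  second alternative of Theorem~\ref{sharp} for $\ell=\delta/2$ and
  $\Delta=\delta/4$. Therefore
  \begin{equation}\label{lower}
    \theta_\infty(\delta/2)\geq c\,\delta^C .
  \end{equation}

  Suppose that $\{|F|<\delta/2\}$ contains a path from $\Lambda_1$ to
  $\partial\Lambda_n$ for every $n$, an event of probability
  $\theta_\infty(\delta/2)$. The compact set
  $\Lambda_1\cap\{|F|\leq\delta/2\}$ meets only finitely many components of
  the open set $\{|F|<\delta\}$. One of them contains infinitely many of these
  paths, so it is unbounded. It contains a point $x\in\Lambda_1$ with
  $|F(x)|\leq\delta/2$. If in addition $|\nabla F|\leq1/\delta$ on
  $\Lambda_2$, then it contains the open ball of radius $\delta^2/2$ around
  $x$.

  The expected volume of the part of $\Lambda_2$ covered by unbounded
  components is $4^d\Theta(\delta)$. Hence, by Lemma~\ref{basic},
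  $$\Theta(\delta)\geq c\,\delta^{2d}
  \Big(\theta_\infty(\delta/2)-Ce^{-c/\delta^2}\Big).$$
  Together with~\eqref{lower}, this proves the lower bound for small
  $\delta$. It extends to $(0,1]$ because $\Theta$ is non-decreasing. By
  ergodicity, for each $\delta>0$ an unbounded component exists almost surely.
  By monotonicity this holds for all $\delta$ simultaneously.
\end{preuve}

\begin{preuve}[ of the second assertion]
  Fix an integer $m\geq1$. The covariance of $F$ tends to zero and $F(0)$ is
  non-degenerate. So there is an integer $L\geq2$ such that the density of
  $(F(x_1),\dots,F(x_m))$ is bounded, uniformly over all points at mutual
  distances at least $L$.

  Let $\delta$ be small, $A=\delta^{-1/(2d)}$ and $\eta=\delta/A$. For
  $1\leq i\leq m$, choose an $\eta$-net of $\partial\Lambda_{iL}$ with at most
  $C_m\eta^{1-d}$ points. A path from $\Lambda_1$ to $\partial\Lambda_{mL}$
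  meets each of these $m$ boundaries. If $|F|<\delta$ on the path and
  $|\nabla F|\leq A$ on $\Lambda_{mL}$, then each net contains a point where
  $|F|<2\delta$. Since $k\geq d$, a union bound gives
  $$\theta_\infty(\delta)\leq C_m\big(\delta^k\eta^{1-d}\big)^m
  +C_me^{-c_mA^2}\leq C_m\,\delta^{m/2}.$$
  Take $m>2C$, where $C$ is the exponent in Theorem~\ref{sharp}. For $\delta$
  small enough, the first alternative of that theorem fails with
  $\ell=\delta$ and $\Delta=\delta/2$. Hence $\theta_\infty(\delta/2)=0$. By
  stationarity, $\{|F|<\delta/2\}$ almost surely has no unbounded component.
\end{preuve}

\subsection{Proof of Proposition~\ref{cross}}

\paragraph{Heuristics of the proof.}

We build a twisted version $G$ of the field, whose zero set is forced to
cross every shell centered at the origin. On a ball away from the origin, the
twist can be absorbed into a change of white noise, up to a small error. A
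bounded number of such balls is enough to catch the crossing.

\medskip

Write $S_R=\{x\in\R^d:10R\leq|x|\leq20R\}$.

\begin{lemma}\label{twist}
  Under the hypotheses of Proposition~\ref{cross}, there is a continuous
  random map $G$ from $\R^d\setminus\{0\}$ to a Euclidean space such that:
  \begin{enumerate}
  \item for every $R$, the set $\{G=0\}\cap S_R$ has a connected component
    meeting both boundary spheres of $S_R$;
  \item for every $x_0\in S_R$ there is a field $F'$ with the law of $F$,
    defined on the same probability space as $G$, such that
    $$\bfp\Big[\sup_{B(x_0,2R)}\big|\,|G|-|F'|\,\big|>R^{-\kappa/2}\Big]
    \underset{R\to\infty}{\longrightarrow}0,$$
    uniformly in $x_0$.
  \end{enumerate}
\end{lemma}

\begin{preuve}
  \emph{Case (S1).} Set $G(x)=(F(x)-F(-x))/\sqrt2$. This map is odd, so the
  first property follows from Lemma~\ref{topo}.

  Let $\check W_j$ be the image of $W_j$ under $y\mapsto-y$, and let
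  $W_j^\pm=(W_j\pm\check W_j)/\sqrt2$. Since $q_j$ is even,
  $$G(x)=\sum_j\int q_j(x-y)\,W_j^-(dy).$$
  Let $H=\{y:y\cdot x_0>0\}$. The noises $W_j^+$ and $W_j^-$ are independent,
  and the restriction of either of them to $H$ or to $-H$ is a white noise.
  So we obtain independent white noises $W_j'$ on $\R^d$ by taking $W_j^-$ on
  $H$ and $W_j^+$ on $-H$. Let $F'$ be the field~\eqref{rep} built from them.
  Then
  $$X(x):=G(x)-F'(x)=-\sqrt2\sum_j\int_{-H}q_j(x-y)\,\check W_j(dy).$$
  The ball $B(x_0,2R)$ is at distance at least $8R$ from $-H$. Hence on this
  ball $\bfe|X(x)|^2\leq CR^{-2\kappa}$ by~\eqref{tail}. Also
  $\bfe|X(x)-X(x')|^2\leq C|x-x'|^2$, because the same bound holds for $G$
  and for $F'$. By Lemma~\ref{sup}, the supremum of $|X|$ on the ball is
  $O(R^{-\kappa}\sqrt{\log R})$ with probability tending to one.

  \medskip\noindent\emph{Case (S2).} Let $F^1,F^2$ be independent copies of
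  $F$, built from noises $W_j^1,W_j^2$ which we view as complex. Let
  $\pi:\Ss^3\subset\C^2\to\Ss^2$ be the Hopf fibration. For $x\neq0$, let
  $\mathcal L_x\subset\C^2$ be the complex line spanned by the fibre
  $\pi^{-1}(x/|x|)$. Define $G(x)$ as the orthogonal projection of
  $(F^1(x),F^2(x))$ onto $\mathcal L_x$. The first property again follows
  from Lemma~\ref{topo}.

  The Hopf fibration has a smooth section over each closed hemisphere, with
  derivatives bounded uniformly in the hemisphere. So on $B(x_0,2R)$ we can
  choose a unit vector $v(x)=(v_1(x),v_2(x))\in\mathcal L_x$ which is a
  $C/R$-Lipschitz function of $x$. Extend $v$ to $\R^3$ by composing it with
  the nearest-point projection onto the ball. The extension is still
  $C/R$-Lipschitz and of norm one. Therefore
  $$W_j'(dy)=\overline{v_1(y)}\,W_j^1(dy)+\overline{v_2(y)}\,W_j^2(dy)$$
  defines independent noises with the same law as the $W_j$. Let $F'$ be the
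  field built from them.

  On the ball we have $|G|=|\overline{v_1}F^1+\overline{v_2}F^2|$. As the
  kernels are complex scalars, the difference
  $X=\overline{v_1}F^1+\overline{v_2}F^2-F'$ equals
  $$X(x)=\sum_j\sum_{i=1,2}\int q_j(x-y)\,
  \overline{\big(v_i(x)-v_i(y)\big)}\;W_j^i(dy).$$
  Since $|v(x)-v(y)|\leq C\min(1,|x-y|/R)$, the bound~\eqref{tail} gives
  $\bfe|X(x)|^2\leq CR^{-2\kappa}$. The increments of $X$ satisfy the same
  bound as before, and Lemma~\ref{sup} concludes in the same way.
\end{preuve}

\begin{preuve}[ of Proposition~\ref{cross}]
  Cover $S_R$ by balls $B(x_i,R)$, $1\leq i\leq N$, with $x_i\in S_R$ and $N$
  depending only on $d$. The connected set provided by Lemma~\ref{twist} lies
  in a single component of the open set $\{|G|<\delta/2\}$. This open set
  therefore contains a path joining the two boundary spheres of $S_R$. The
  path starts in some $B(x_i,R)$ and has diameter at least $10R$, so it leaves
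  $B(x_i,2R)$.

  Hence there is a deterministic index $i$ such that, with probability at
  least $1/N$, the set $\{|G|<\delta/2\}\cap B(x_i,2R)$ contains a path from
  $B(x_i,R)$ to $\partial B(x_i,2R)$. Apply the second property of
  Lemma~\ref{twist} with $x_0=x_i$. For $R$ large, with probability at least
  $1/(2N)$ such a path exists in $\{|F'|<\delta\}$. We conclude by
  stationarity.
\end{preuve}

\section{Proof of Theorem~\ref{sharp}}\label{proofsharp}

In this section $F$ satisfies~\eqref{decay} and $\varphi$ is any
$1$-Lipschitz function. The constants $c$ and $C$ do not depend on $\varphi$,
on the levels, or on the parameters $\ep$ and $n$ below. We write
$$\beta=d+3b,\qquad\gamma=\frac{\min(a,b)}{2d}\in(0,1),\qquad
s_n(\ell)=\frac1n\sum_{m=0}^{n-1}\theta_m(\ell).$$
The sequence $\theta_n(\ell)$ is non-increasing, so $s_n(\ell)$ is
non-increasing and tends to $\theta_\infty(\ell)$. Moreover
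$s_n(\ell)\geq\max(\theta_n(\ell),1/n)$. The theorem will follow by iterating
the next estimate.

\begin{proposition}\label{step}
  There is $c_0>0$ such that for all $\ell\in\R$, $\ep\in(0,1]$ and $n\geq2$,
  $$\theta_n(\ell-3\ep)\leq2\exp\big(-c_0\,\ep^2\,s_n(\ell)^{-\gamma}\big).$$
\end{proposition}

\subsection{A local approximation of the field}

Let $\cq_j$ be the partition of $\R^d$ into dyadic cubes of side $2^j$, and
let $\cq=\bigcup_{j\ge0}\cq_j$. Whenever a cube $Q$ appears, $j$ denotes the
index such that $Q\in\cq_j$, and $z_Q$ is the center of $Q$. Set
$$\jap x=1+2^{-j}|x-z_Q|,\qquad \si_Q(x)=2^{-aj}\jap x^{-\beta},\qquad
V_Q(x)=\int_Qq_j(x-y)\,W_j(dy).$$
The fields $V_Q$ are independent. For every $p>d$,
\begin{equation}\label{sum}
  \sup_{j\geq0}\ \sup_{x\in\R^d}\ \sum_{Q\in\cq_j}\jap x^{-p}<\infty .
\end{equation}
Covering $x-Q$ by a bounded number of balls of radius $2^j$, we get
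from~\eqref{decay} that
\begin{equation}\label{block}
  \int_Q\big(|q_j(x-y)|^2+|\nabla q_j(x-y)|^2\big)\,dy\leq C\si_Q(x)^2 .
\end{equation}
By Lemma~\ref{sup}, each $V_Q$ has a continuous version, and
\begin{equation}\label{blocksup}
  \forall t\geq0,\quad
  \bfp\Big[\sup_{B(x,1)}|V_Q|>t\,\si_Q(x)\Big]\leq Ce^{-ct^2}.
\end{equation}
Since $\sum_Q\si_Q(x)<\infty$ by~\eqref{sum}, almost surely
$F=\sum_QV_Q$, and the series converges absolutely and locally uniformly.

\begin{lemma}\label{Y}
  The variables
  $Y_Q=\sup_{x\in\R^d}2^{aj/2}\jap x^{d+2b}\,|V_Q(x)|$ satisfy
  $\bfp[Y_Q>t]\leq Ce^{-ct^2}$ for all $t\geq0$, uniformly in $Q$.
\end{lemma}

\begin{preuve}
  We may assume $t\geq1$. Let $\Gamma$ be a lattice such that the unit balls
  centered at its points cover $\R^d$. By~\eqref{blocksup},
  $$\bfp[Y_Q>t]\leq\sum_{x\in\Gamma}
  C\exp\big(-c\,t^2\,2^{aj}\jap x^{2b}\big).$$
  A product of three numbers which are at least $1$ is at least their mean.
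  So the sum is at most
  $Ce^{-ct^2}e^{-c2^{aj}}\sum_{x\in\Gamma}\exp(-c\jap x^{2b})$. The last sum
  is $O(2^{jd})$, and $2^{jd}e^{-c2^{aj}}$ is bounded.
\end{preuve}

Fix $\ep\in(0,1]$. By~\eqref{sum}, there is a constant $c_1>0$ such that the
functions
$$\tau_Q(x)=c_1\,\ep\,2^{-aj/2}\jap x^{-d-b}$$
satisfy $\sum_Q\tau_Q(x)\leq\ep$ for all $x$. For $\tau>0$ and $v\in\R^k$, let
$\Pi_\tau(v)$ be the projection of $v$ onto the ball $B(0,\tau)$. The map
$v\mapsto v-\Pi_\tau(v)$ is $1$-Lipschitz, vanishes on that ball, and moves
each point by at most $\tau$. Define
$$\tilde V_Q(x)=V_Q(x)-\Pi_{\tau_Q(x)}\big(V_Q(x)\big),\qquad
\tilde F=\sum_{Q\in\cq}\tilde V_Q .$$
Since $|\tilde V_Q|\le|V_Q|$, the field $\tilde F$ is continuous, and
\begin{equation}\label{close}
  \sup_{\R^d}|\tilde F-F|\leq\ep .
\end{equation}

Let $L_Q$ be the least integer $l\geq0$ such that $Y_Q\leq c_1\ep\,2^{bl}$.
If $\tilde V_Q(x)\neq0$, then $|V_Q(x)|>\tau_Q(x)$, which forces
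$\jap x^b<Y_Q/(c_1\ep)$. Hence
\begin{equation}\label{support}
  \tilde V_Q\text{ vanishes outside }B_{Q,L_Q},\qquad\text{where }
  B_{Q,l}=B(z_Q,2^{j+l}).
\end{equation}
Set $p_{Q,l}=\min(1,2\,\bfp[L_Q=l])$. By Lemma~\ref{Y},
$p_{Q,l}\leq C\exp(-c\,\ep^24^{bl})$. Considering separately the cases where
$\ep2^{bl}$ is large and where it is bounded, we obtain
\begin{equation}\label{rare}
  \frac1{\sqrt{\log(e/p_{Q,l})}}\leq\frac C\ep\,2^{-bl},
\end{equation}
the left side being zero when $p_{Q,l}=0$.

\subsection{Independent variables and their influences}

Let $\xi_Q$ be the sequence of coordinates of $W_j$ in an orthonormal basis of
$L^2(Q;\R^k)$. The $\xi_Q$ are independent sequences of standard normal
variables, and $V_Q$ and $L_Q$ are functions of $\xi_Q$.

We now generate $\xi_Q$ in such a way that one can check that $L_Q$ is not
large without looking at $\xi_Q$. Let $\nu_{Q,l}=\bfp[L_Q=l]/\bfp[L_Q\leq l]$,
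with $0/0=0$. Take independent variables $U_{Q,l}$, for $Q\in\cq$ and
$l\geq0$, as follows. With probability $1-\nu_{Q,l}$, the variable $U_{Q,l}$
is \emph{empty}. Otherwise it is a sample of $\xi_Q$ conditioned on $L_Q=l$.
Whenever $\bfp[L_Q\leq l]>0$,
$$\prod_{l'>l}(1-\nu_{Q,l'})=\prod_{l'>l}
\frac{\bfp[L_Q\leq l'-1]}{\bfp[L_Q\leq l']}=\bfp[L_Q\leq l].$$
So for each $Q$ there is almost surely a largest $l$ such that $U_{Q,l}$ is
not empty, and it has the law of $L_Q$. The corresponding variable $U_{Q,l}$
has the law of $\xi_Q$, and from now on we take it as the definition of
$\xi_Q$.

\begin{lemma}\label{local}
  For every $D\subset\R^d$, the restriction of $\tilde F$ to $D$ is
  determined by the variables $U_{Q,l}$ such that $B_{Q,l}$ meets $D$.
\end{lemma}

\begin{preuve}
  For a given $Q$, these are the variables $U_{Q,l}$ with $l$ at least some
  $l_0$. If they are all empty, then $L_Q<l_0$, and $\tilde V_Q$ vanishes on
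  $D$ by~\eqref{support}. Otherwise, the last non-empty one is $\xi_Q$.
\end{preuve}

Fix $n\geq2$. Define the level at which $\tilde F$ connects $\Lambda_1$ to
$\partial\Lambda_n$,
$$T=\inf_{\mathcal P}\ \max_{x\in\mathcal P}\ \varphi(\tilde F(x)),$$
where the infimum is over all paths $\mathcal P$ in $\Lambda_n$ from
$\Lambda_1$ to $\partial\Lambda_n$. Let $\tilde\theta(t)=\bfp[T<t]$, and let
$\Inf_{Q,l}(t)$ be the influence of $U_{Q,l}$ on the event $\{T<t\}$.

\begin{lemma}\label{influences}
  For all $t_0<t_1$,
  $$\sum_{Q\in\cq}\sum_{l\geq0}2^{(j+l)d\gamma}
  \int_{t_0}^{t_1}\Inf_{Q,l}(t)\,dt\leq\frac C\ep\,\tilde\theta(t_1).$$
\end{lemma}

\begin{preuve}
  Let $u=\min(t_1,\max(t_0,T))$, viewed as a function of $(\xi_Q)_{Q\in\cq}$.
  Shift each $\xi_Q$ by a vector $h_Q\in\ell^2$. By~\eqref{block} and the
  Cauchy-Schwarz inequality, $V_Q(x)$ changes by at most
  $C\|h_Q\|\si_Q(x)$, and hence so does $\tilde V_Q(x)$. Since $\varphi$ is
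  $1$-Lipschitz, $u$ changes by at most
  \begin{equation}\label{shift}
    C\sup_{x\in\R^d}\sum_Q\|h_Q\|\,\si_Q(x).
  \end{equation}
  As $\sum_Q\si_Q(x)^2$ is bounded, $u$ is Lipschitz in the sense of
  Section~\ref{ineq}. Denote by $D_Qu$ its gradient with respect to $\xi_Q$.

  Consider a point where $u$ is differentiable. For finitely many cubes $Q$,
  take $h_Q$ of norm $2^{jd\gamma}$ in the direction of $D_Qu$, and take
  $h_Q=0$ for the others. Differentiating along $h$ and using~\eqref{shift},
  then letting the finite set of cubes increase to $\cq$, we find
  $$\sum_Q2^{jd\gamma}\|D_Qu\|\leq C\sup_x\sum_Q2^{jd\gamma}\si_Q(x)\leq C.$$
  The last inequality follows from~\eqref{sum} and $d\gamma\leq a/2$. On the
  event $\{T\geq t_1\}$, the function $u$ attains its maximum, so its gradient
  vanishes. Therefore
  \begin{equation}\label{gradient}
    \sum_Q2^{jd\gamma}\,\bfe\|D_Qu\|\leq C\,\tilde\theta(t_1).
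  \end{equation}

  Now fix $(Q,l)$ and resample $U_{Q,l}$. Denote the new values by $\xi_Q'$,
  $L_Q'$ and $u'$. Then
  $$\int_{t_0}^{t_1}\Inf_{Q,l}(t)\,dt=\bfe|u-u'|.$$
  The sequences $\xi_Q$ and $\xi_Q'$ both have the standard Gaussian law.
  They are equal outside the event $E=\{L_Q=l\}\cup\{L_Q'=l\}$, which has
  probability at most $p_{Q,l}$. Condition on the variables attached to all
  the other cubes, which are independent of $(\xi_Q,\xi_Q',E)$. Let $m$ be a
  conditional median of $u$, hence also of $u'$. We have
  $$|u-u'|\leq|u-m|\,\un_E+|u'-m|\,\un_E .$$
  Apply Lemma~\ref{iso} to each term, remove the conditioning, and
  use~\eqref{rare}. This gives
  $$\bfe|u-u'|\leq\frac C\ep\,2^{-bl}\,\bfe\|D_Qu\|.$$
  Multiply by $2^{(j+l)d\gamma}$ and sum. The sum over $l$ converges because
  $d\gamma\leq b/2$, and the sum over $Q$ is bounded by~\eqref{gradient}.
\end{preuve}

\subsection{The exploration}

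\begin{lemma}\label{explore}
  For all $\ell\in\R$ and $t\leq\ell-\ep$,
  $$\tilde\theta(t)\big(1-\tilde\theta(t)\big)\leq
  C\,s_n(\ell)^\gamma\sum_{Q\in\cq}\sum_{l\geq0}2^{(j+l)d\gamma}\,
  \Inf_{Q,l}(t).$$
\end{lemma}

\begin{preuve}
  Write $s=s_n(\ell)$ and $\mathcal O=\Lambda_n\cap\{\varphi(\tilde F)<t\}$.
  By~\eqref{close}, $\mathcal O\subset\{\varphi(F)<\ell\}$.

  Gather all the variables $U_{Q,l}$ with $2^{j+l}\geq n$ into a single
  variable $U_\infty$. Among the remaining ones, only finitely many have a
  ball $B_{Q,l}$ which meets $\Lambda_n$. By Lemma~\ref{local}, the event
  $\{T<t\}$ depends only on these and on $U_\infty$, so Theorem~\ref{osss} is
  applicable.

  A \emph{cell} is a cube $z+[0,1]^d\subset\Lambda_n$ with $z\in\Z^d$. To
  \emph{open} a cell is to reveal all the variables $U_{Q,l}$ whose ball meets
  it. This determines $\tilde F$ on the cell. For $m\in\{1,\dots,n\}$,
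  consider the following algorithm.
  \begin{itemize}
  \item Reveal $U_\infty$, and open all the cells meeting $\partial\Lambda_m$.
  \item As long as some unopened cell is joined to $\partial\Lambda_m$ by a
    path of $\mathcal O$ contained in the union of the opened cells, open the
    first such cell in a fixed order.
  \end{itemize}
  When the algorithm stops, every path of $\mathcal O$ which meets
  $\partial\Lambda_m$ is contained in the union of the opened cells. Every
  path from $\Lambda_1$ to $\partial\Lambda_n$ meets $\partial\Lambda_m$, so
  the algorithm determines whether $T<t$.

  Let $r=\big|\,|z|_\infty-m\big|$. If $r\geq2$ and the cell $z+[0,1]^d$ is
  opened, then $\{\varphi(F)<\ell\}$ contains a path from $z+\Lambda_1$ to
  $z+\partial\Lambda_r$. So in all cases this cell is opened with probability
  at most $\theta_r(\ell)$. As $m$ varies, $r$ takes each value in
  $\{0,\dots,n\}$ at most twice. The average over $m$ of the probability that
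  a given cell is opened is thus at most $4s$.

  The ball $B_{Q,l}$ meets at most $C2^{(j+l)d}$ cells. Hence, for
  $2^{j+l}<n$, the average over $m$ of the probability that $U_{Q,l}$ is
  revealed is at most
  $$\min\big(1,C2^{(j+l)d}s\big)\leq C\,2^{(j+l)d\gamma}s^\gamma .$$
  For the members of $U_\infty$, which are always revealed, the same bound
  holds because $2^{(j+l)d}s\geq ns\geq1$. Apply Theorem~\ref{osss} for each
  $m$, bound the influence of $U_\infty$ by Remark~\ref{group}, and average
  over $m$.
\end{preuve}

\begin{preuve}[ of Proposition~\ref{step}]
  Write $s=s_n(\ell)$. If $s>1/2$, the claimed bound is at least $1$ provided
  $c_0$ is small enough. So assume $s\leq1/2$. For $t\leq\ell-\ep$, we then
  have $\tilde\theta(t)\leq\theta_n(\ell)\leq1/2$ by~\eqref{close}.

  Let $t_0<t_1\leq\ell-\ep$. Integrate the inequality of Lemma~\ref{explore}
  over $[t_0,t_1]$ and apply Lemma~\ref{influences}. Since $\tilde\theta$ is
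  non-decreasing, there is a constant $C_1$ such that
  $$(t_1-t_0)\,\tilde\theta(t_0)\leq\frac{C_1s^\gamma}{\ep}\,
  \tilde\theta(t_1).$$
  In other words, below $\ell-\ep$, lowering the level by $2C_1s^\gamma/\ep$
  divides $\tilde\theta$ by at least two. This can be done
  $\lfloor\ep^2/(2C_1s^\gamma)\rfloor$ times between $\ell-\ep$ and
  $\ell-2\ep$. Using~\eqref{close} once more,
  $$\theta_n(\ell-3\ep)\leq\tilde\theta(\ell-2\ep)\leq
  2\cdot2^{-\ep^2/(2C_1s^\gamma)},$$
  which is the required bound.
\end{preuve}

\subsection{The iteration}

\begin{preuve}[ of Theorem~\ref{sharp}]
  Choose $c_2\in(0,1/2]$ so small that $6\,c_2^{\gamma/4}\leq1$ and
  \begin{equation}\label{small}
    \forall\eta\in(0,c_2],\quad
    2\exp\big(-c_0\eta^{-\gamma/2}\big)\leq\eta^2/2 .
  \end{equation}
  Set $\eta_0=c_2\Delta^{4/\gamma}$ and suppose that
  $\theta_\infty(\ell)<\eta_0$. We must prove the second alternative.

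  There is $N_0\geq2$ such that $s_n(\ell)\leq\eta_0$ for all $n\geq N_0$.
  Starting from $\ell_0=\ell$, define
  $$\eta_{i+1}=\eta_i^2,\qquad \ell_{i+1}=\ell_i-3\eta_i^{\gamma/4},\qquad
  N_{i+1}=4N_i\,\eta_i^{-2}.$$
  Since $\sum_i3\eta_i^{\gamma/4}\leq6\eta_0^{\gamma/4}\leq\Delta$, we have
  $\ell_i\geq\ell-\Delta$ for all $i$.

  We show by induction that $s_n(\ell_i)\leq\eta_i$ for all $n\geq N_i$.
  Assume this for some $i$. Proposition~\ref{step} with
  $\ep=\eta_i^{\gamma/4}$, together with~\eqref{small}, gives
  \begin{equation}\label{induction}
    \forall n\geq N_i,\quad\theta_n(\ell_{i+1})\leq
    2\exp\big(-c_0\eta_i^{-\gamma/2}\big)\leq\eta_i^2/2 .
  \end{equation}
  For $n\geq N_{i+1}$, it follows that
  $s_n(\ell_{i+1})\leq2N_i/n+\eta_i^2/2\leq\eta_{i+1}$. This completes the
  induction.

  Finally, $2^{i+1}\leq2^{2^i}\leq\eta_i^{-1}$, so that
  $$N_{i+1}=4^{i+1}N_0\,\eta_0^2\,\eta_i^{-4}\leq N_0\,\eta_i^{-6}.$$
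  If $N_i\leq n<N_{i+1}$, then $\eta_i^{-1}\geq(n/N_0)^{1/6}$,
  and~\eqref{induction} yields
  $$\theta_n(\ell-\Delta)\leq2\exp\big(-c_0(n/N_0)^{\gamma/12}\big).$$
  For large $n$ this is at most $\exp(-n^{\gamma/13})$. The theorem follows
  with $C=4/\gamma$ and $c=\min(c_2,\gamma/13)$.
\end{preuve}

\section{Appendix}

\subsection*{Zero sets which cross a shell}

Let $S=\{x\in\R^d:r\leq|x|\leq2r\}$ for some $r>0$. Recall that
$\pi:\Ss^3\to\Ss^2$ is the Hopf fibration, and that for
$x\in\R^3\setminus\{0\}$, the line $\mathcal L_x\subset\C^2$ is spanned by
$\pi^{-1}(x/|x|)$.

\begin{lemma}\label{topo}
  Let $G$ be a continuous map on $S$ of one of the following two types:
  \begin{enumerate}
  \item $G:S\to\R^k$ is odd and $k<d$;
  \item $d=3$, $G:S\to\C^2$, and $G(x)\in\mathcal L_x$ for all $x$.
  \end{enumerate}
  Then $Z=\{G=0\}$ has a connected component which meets both boundary
  spheres of $S$.
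\end{lemma}

\begin{preuve}
  Suppose not. We use the following separation
  theorem~\cite[Chapter~I]{Whyburn}: if no component of a compact metric space
  meets two given closed subsets, then the space can be split into two
  disjoint closed parts, one containing each subset. So $Z=Z_0\sqcup Z_1$,
  where $Z_0$ and $Z_1$ are compact, $Z_0$ avoids the outer sphere and $Z_1$
  avoids the inner one. In the first case $Z=-Z$. Replacing $Z_0$ by
  $Z_0\cap(-Z_0)$ and $Z_1$ by its complement in $Z$, we may then assume that
  both parts are symmetric.

  The closed sets $B(0,r)\cup Z_0$ and $\{|x|\geq2r\}\cup Z_1$ are disjoint.
  Let $w$ be a smooth function on $\R^d$, equal to $1$ on the former and to
  $0$ on the latter. In the first case we take $w$ even. Let $t\in(0,1)$ be a
  regular value of $w$, and let $\Omega=\{w>t\}$. This is a bounded open set
  containing the origin. Its boundary $\Sigma$ is a compact smooth
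  hypersurface contained in $S\setminus Z$.

  In the first case $\Omega$ is symmetric. The Borsuk-Ulam theorem states that
  a continuous odd map to $\R^k$, with $k<d$, defined on the boundary of a
  bounded symmetric open neighbourhood of $0$ in $\R^d$, has a zero,
  see~\cite[Section 4]{Deimling}. This contradicts $\Sigma\cap Z=\emptyset$.

  In the second case, orient $\Sigma$ as the boundary of $\Omega$. The map
  $x\mapsto x/|x|$ from $\Sigma$ to $\Ss^2$ has degree one, because
  $0\in\Omega$. But it equals $\pi\circ(G/|G|)$, so it factors through
  $\Ss^3$. Since $H_2(\Ss^3)=0$, its degree is zero, a contradiction.
\end{preuve}

\begin{thebibliography}{99}

\bibitem{AdlerTaylor}
{\sc R.~J. Adler and J.~E. Taylor}, {\em Random fields and geometry},
Springer, New York, 2007.

\bibitem{BG}
{\sc V.~Beffara and D.~Gayet}, {\em Percolation of random nodal lines}, Publ.
Math. Inst. Hautes \'Etudes Sci., 126 (2017), pp.~131--176.

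\bibitem{BerryDennis}
{\sc M.~V. Berry and M.~R. Dennis}, {\em Phase singularities in isotropic
  random waves}, Proc. R. Soc. Lond. A, 456 (2000), pp.~2059--2079.

\bibitem{Bogachev}
{\sc V.~I. Bogachev}, {\em Gaussian measures}, Math. Surveys Monogr. 62,
Amer. Math. Soc., Providence, RI, 1998.

\bibitem{Deimling}
{\sc K.~Deimling}, {\em Nonlinear functional analysis}, Springer, Berlin,
1985.

\bibitem{DM}
{\sc V.~Dewan and S.~Muirhead}, {\em Upper bounds on the one-arm exponent for
  dependent percolation models}, arXiv:2102.12123.

\bibitem{DRT}
{\sc H.~Duminil-Copin, A.~Raoufi, and V.~Tassion}, {\em Sharp phase transition
  for random-cluster and Potts models via decision trees}, Ann. of Math. (2),
189 (2019), pp.~75--99.

\bibitem{DRT2}
{\sc H.~Duminil-Copin, A.~Raoufi, and V.~Tassion}, {\em Exponential decay of
  connection probabilities for subcritical Voronoi percolation in $\R^d$},
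Probab. Theory Related Fields, 173 (2019), pp.~479--490.

\bibitem{DRRV}
{\sc H.~Duminil-Copin, A.~Rivera, P.-F. Rodriguez, and H.~Vanneuville}, {\em
  Existence of an unbounded nodal hypersurface for smooth Gaussian fields in
  dimension $d\geq3$}, Ann. Probab., 51 (2023), arXiv:2108.08008.

\bibitem{Jen}
{\sc F.~Jendrzejewski et al.}, {\em Three-dimensional localization of
  ultracold atoms in an optical disordered potential}, Nature Physics, 8
(2012), arXiv:1108.0137.

\bibitem{Ledoux}
{\sc M.~Ledoux}, {\em Isoperimetry and Gaussian analysis}, in Lectures on
probability theory and statistics (Saint-Flour, 1994), Lecture Notes in Math.
1648, Springer, 1996, pp.~165--294.

\bibitem{Muirhead}
{\sc S.~Muirhead}, {\em Percolation of strongly correlated Gaussian fields II.
  Sharpness of the phase transition}, arXiv:2206.10724.

\bibitem{MRV}
{\sc S.~Muirhead, A.~Rivera, and H.~Vanneuville}, {\em The phase transition
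  for planar Gaussian percolation models without FKG}, with an appendix by
L.~K\"ohler-Schindler, Ann. Probab., 51 (2023), arXiv:2010.11770.

\bibitem{NahumChalker}
{\sc A.~Nahum and J.~T. Chalker}, {\em Universal statistics of vortex lines},
Phys. Rev. E, 85 (2012), arXiv:1112.4818.

\bibitem{OSSS}
{\sc R.~O'Donnell, M.~Saks, O.~Schramm, and R.~A. Servedio}, {\em Every
  decision tree has an influential variable}, in 46th Annual IEEE Symposium on
Foundations of Computer Science, 2005, pp.~31--39.

\bibitem{ODFP}
{\sc K.~O'Holleran, M.~R. Dennis, F.~Flossmann, and M.~J. Padgett}, {\em
  Fractality of light's darkness}, Phys. Rev. Lett., 100 (2008), 053902.

\bibitem{PGMP}
{\sc S.~Pilati, S.~Giorgini, M.~Modugno, and N.~Prokof'ev}, {\em Dilute Bose
  gas with correlated disorder: a path integral Monte Carlo study}, New J.
Phys., 12 (2010), arXiv:1002.3704.

\bibitem{RV}
{\sc A.~Rivera and H.~Vanneuville}, {\em The critical threshold for
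  Bargmann-Fock percolation}, Ann. H. Lebesgue, 3 (2020), arXiv:1711.05012.

\bibitem{Severo}
{\sc F.~Severo}, {\em Sharp phase transition for Gaussian percolation in all
  dimensions}, Ann. H. Lebesgue, 5 (2022), arXiv:2105.05219.

\bibitem{SY}
{\sc S.~Sheffield and A.~Yadin}, {\em Tricolor percolation and random paths in
  3D}, Electron. J. Probab., 19 (2014), arXiv:1309.7490.

\bibitem{VV}
{\sc T.~Vachaspati and A.~Vilenkin}, {\em Formation and evolution of cosmic
  strings}, Phys. Rev. D, 30 (1984), pp.~2036--2045.

\bibitem{Whyburn}
{\sc G.~T. Whyburn}, {\em Topological analysis}, Princeton University Press,
1958.

\end{thebibliography}

\end{document}
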